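\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\epsilon}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}

\title{Multiplicative error sparsification for every CSP:\\Linear size via subexponential branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparsifiability of a weighted constraint satisfaction problem (CSP) is governed by its chain length, which can be of order $n^r$ for $n$ variables and arity $r$. We show that this obstruction disappears after a subexponential case distinction. For every $\delta>0$, the assignments of any weighted instance can be partitioned into $2^{\delta n}$ cells, each defined by $O(n)$ local conditions, so that on each cell the instance has a $(1\pm\eps)$ sparsifier with $O(n/\eps^2)$ constraints. The construction is deterministic, and the size is optimal in both $n$ and $\eps$. This extends the sparsification lemma of Impagliazzo, Paturi and Zane [JCSS 2001] from satisfiability to the cost of every assignment. Together with the recent subexponential algorithms for sparse instances, it gives a $2^{o(n)}$-time approximation scheme for every weighted Min-CSP, at any density.
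\end{abstract}

\section{Introduction}

A weighted CSP assigns to each $x\in[q]^n$ a cost $w(x)$, the total weight of the constraints that $x$ violates. A $(1\pm\eps)$ \emph{sparsifier} is a reweighted subset of the constraints that preserves all of these costs up to a factor $1\pm\eps$. The model case is graph cuts, where $O(n/\eps^2)$ edges suffice \cite{BK96,BSS12}. Kogan and Krauthgamer \cite{KK15} asked how far this extends to other constraints.

The answer, due to Brakensiek and Guruswami \cite{BG25}, is phrased in terms of the set system $\mathcal S$ that records which constraints each assignment violates. Its \emph{chain length} $\CL(\mathcal S)$ is the length of the longest strictly increasing chain of nonempty unions of members of $\mathcal S$. Brakensiek, Guruswami and Putterman sharpened the answer as follows.

\begin{theorem}[Theorem 1.2 of \cite{BGP26}]\label{thm:BGP}
Every weighted set system $\mathcal S$ has a $(1\pm\eps)$ sparsifier of size $\CL(\mathcal S)\cdot\log^{2+o(1)}(\CL(\mathcal S)/\eps)/\eps^2$.
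\end{theorem}

For suitable weights, $\CL(\mathcal S)$ constraints are also necessary \cite{BG25}. Two obstacles thus stand between this theory and general algorithms. The first is that many basic CSPs have large chain length. The 3-SAT formula consisting of all $\binom n3$ monotone clauses cannot lose even one of them. The second is that the proof of Theorem~\ref{thm:BGP} gives no efficient construction.

For satisfiability alone, there is a classical way around both obstacles. The sparsification lemma of Impagliazzo, Paturi and Zane \cite{IPZ01} writes any CNF of bounded width as a disjunction of $2^{\delta n}$ formulas with $O(n)$ clauses each. However, it only distinguishes zero cost from nonzero cost. Its basic step infers that an assignment which falsifies the common part of many clauses satisfies all of their remaining parts, and this inference fails once violations are allowed.

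\subsection{Main Result}

We prove a theorem with the guarantee of Theorem~\ref{thm:BGP} and the size of \cite{IPZ01}. It applies to any sum of nonnegative functions of at most $r$ variables each, with no assumption on the weights. A \emph{cell of size $s$} is a set of assignments defined by $s$ conditions on at most $r$ variables each (see Section~\ref{sec:prelim}).

\begin{theorem}[Main Result]\label{thm:main}
Let $r\ge1$, $q\ge2$ and $\delta\in(0,1)$, and put $K=c_0r^2q\,\delta^{-1}\log(rq/\delta)$, where $c_0$ is a large absolute constant. For every instance of arity $r$ on $n\ge K$ variables, there is a partition of $[q]^n$ into at most $2^{\delta n}$ cells of size at most $K^rn$ with the following property. On every cell, and for every $\eps\in(0,1)$, the instance has a $(1\pm\eps)$ sparsifier with
\[
O\left(\frac{K^r\,n\log q}{\eps^2}\right)
\]
constraints. The partition can be computed deterministically in time $2^{\delta n}\cdot\poly$. So can sparsifiers for all cells, if $K^r$ is replaced by $K^{2r}$ in their size.
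\end{theorem}

For fixed $r,q,\delta$, every CSP is therefore piecewise as sparsifiable as graph cuts. Since $K$ is nearly linear in $1/\delta$, the theorem is also meaningful for small $\delta$. For example, for fixed $r$ and $q$, one gets $2^{n^{1-\gamma}}$ cells with sparsifiers of size $\widetilde O(n^{1+r\gamma}/\eps^2)$. On each cell the cost will be either always zero or never zero, so the lemma of \cite{IPZ01}, in the disjoint form of \cite{DHMTW14}, is a special case.

The size $n/\eps^2$ cannot be improved. This holds even if the cells may overlap and the sparsifiers may use new constraints.

\begin{theorem}\label{thm:lower}
There is an absolute constant $\delta_0>0$ such that the following holds for every $r\ge2$, all large $n$, and $n^{-1/4}\le\eps\le2^{-14}$. There is an unweighted instance of Boolean equations $x_u\oplus x_v=b$ such that, if $\{0,1\}^n$ is covered by at most $2^{\delta_0n}$ cells of size at most $s$, and on each cell the cost is approximated within $1\pm\eps$ by an instance of arity $r$ with at most $s$ constraints, then $s=\Omega_r(n/\eps^2)$.
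\end{theorem}

In particular, Theorem~\ref{thm:main} has no exact analogue of linear size.

The proof of Theorem~\ref{thm:main} builds a decision tree whose queries ask if the assignment contains a given pattern of at most $r$ values. A ``no'' acts like a contraction in \cite{Kar93,BGP26}: it rules the pattern out. The branching rule of \cite{IPZ01} lets us get by with $O(n)$ such steps, however large the chain length is. A ``yes'' reveals part of the assignment. We choose the queries by a halving rule, which guarantees that a small number of ``yes'' answers already reveals a constant fraction of the weight that has not been ruled out. At that point, plain sampling gives a sparsifier.

Theorem~\ref{thm:main} does not run in polynomial time, and it does not settle the conjecture of \cite{BGP26} that the logarithms in Theorem~\ref{thm:BGP} can be removed.

\subsubsection{Subexponential Algorithms for Dense Instances}

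The Exponential Time Hypothesis has recently been refuted, and CSPs with $O(n)$ constraints can now be solved exactly in time $2^{o(n)}$ (see Gaspers \cite{Gas26} for a proof and the history). For dense instances, this extends to satisfiability through \cite{IPZ01}, and to additive approximation through sampling. Theorem~\ref{thm:main} extends it to multiplicative approximation. The two corollaries below are our only results that depend on \cite{Gas26}.

\begin{corollary}\label{cor:scheme}
Fix $r,q,p$ and $\eps>0$. Given $p$ instances of arity $r$ on the same $n$ variables, with costs $w_1,\dots,w_p$, one can deterministically compute a list of assignments in time
\[
2^{O(n/(\log n)^{1/(16r)})}\cdot\poly
\]
with the following property. For every $x$, some listed $x'$ uses each value of $[q]$ as often as $x$ does and satisfies $w_i(x')\in(1\pm\eps)w_i(x)$ for all $i$.
\end{corollary}

Hence every weighted Min-CSP has a subexponential approximation scheme, with or without cardinality constraints. To our knowledge this is new already for Min 2-SAT Deletion and Min 3-SAT Deletion. The corollary also covers directed minimum bisection and, with $p=2$, ratios such as the directed sparsest bipartition with general demands.

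\begin{corollary}\label{cor:Z}
Fix $r,q,B$ and $\delta>0$. For every instance, $Z=\sum_xe^{-w(x)}$ can be computed to within additive error $e^{-Bn}$ in deterministic time $2^{\delta n}\cdot\poly$.
\end{corollary}

This gives exponentially small relative error whenever some assignment has cost $O(n)$.

\subsection{Related Work}

\subsubsection{Sparsifiers for codes and CSPs}
Khanna, Putterman and Sudan \cite{KPS24} sparsified linear codes, and with them affine CSPs, to near-linear size. For general unweighted systems, the bounds of \cite{BG25} were improved by Lovett, Meka and Wang \cite{LMW26}, who also ask for algorithmic versions. These works seek one sparsifier for all assignments, so the lower bounds from non-redundancy and chain length apply to them. Our lower bound follows the counting strategy that Carlson, Kolla, Srivastava and Trevisan \cite{CKST19} used for a single cut sketch.

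\subsubsection{Sparsification lemmas and containers}
The flower rule of Section~\ref{sec:flowers} is from \cite{IPZ01}, and its analysis is that of Calabro, Impagliazzo and Paturi \cite{CIP06}. We add one more kind of move to it. Bonnet and Paschos \cite{BP14} gave sparsifiers that preserve approximation for vertex subset problems, and recent subexponential algorithms use related decompositions \cite{KKN26,KPSXZ26}. In those works the constraints being sparsified are hard constraints.

Container theorems \cite{BMS15,ST15} cover the independent sets of a hypergraph by few sets, and \cite{ST15} also treats sets spanning few edges, under codegree conditions. Campos and Samotij \cite{CS24} describe containers by sparse covers, much as our cells are described. Theorem~\ref{thm:main} needs no codegree conditions and treats arbitrary weights and all cost scales at once.

\subsubsection{Connections to learning theory}
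We choose queries by a variant of the halving algorithm from mistake-bound learning \cite{Lit88}, run on small partial assignments. The quantity that we control on each cell is an upper bound on the total sensitivity of Langberg and Schulman \cite{LS10}. The final sampling step is a relative approximation in the sense of \cite{LLS01}.

\subsection*{Organization}

Section~\ref{sec:prelim} fixes notation and records a sampling bound. Section~\ref{sec:branching} builds the decision tree. Section~\ref{sec:sparsifiers} derives Theorem~\ref{thm:main} and its corollaries. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Sparsification Definitions}

We write $\log$ for the binary logarithm. In running times, $r$ and $q$ are constants and $\poly$ is a polynomial in the input length.

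An \emph{instance of arity $r$} is a list of \emph{constraints} $f_1,\dots,f_m:[q]^n\to\mathbb R_{\ge0}$. Each depends on a given \emph{scope} of between $1$ and $r$ variables and is specified by its table of values. For algorithms, the entries and $\eps$ are rational. The \emph{cost} is $w=\sum_ef_e$. In an ordinary weighted CSP, $f_e$ is a weight times the indicator that the $e$th constraint is violated.

\begin{definition}
A \emph{$(1\pm\eps)$ sparsifier on $X\subseteq[q]^n$} is a function $\widetilde w=\sum_e\lambda_ef_e$, with all $\lambda_e\ge0$, such that $\widetilde w(x)\in(1\pm\eps)w(x)$ for every $x\in X$. Its size is the number of nonzero $\lambda_e$.
\end{definition}

Let $V=[n]\times[q]$ and $N=|V|=qn$. We identify an assignment $x$ with the subset $\{(v,x_v):v\in[n]\}$ of $V$. A \emph{pattern} is a nonempty subset of $V$ of size at most $r$. Each table entry of a constraint corresponds to a pattern on its scope. Let $\omega(E)$ be the sum of all entries that correspond to the pattern $E$, and for any $Y\subseteq V$ put
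\[
w(Y)=\sum_{E\subseteq Y}\omega(E).
\]
This function is monotone in $Y$, and it agrees with the cost when $Y$ is an assignment.

\begin{definition}
A \emph{cell of size $s$} is the (possibly empty) set of assignments that satisfy $s$ given conditions, each of the form $E\subseteq x$ or $E\not\subseteq x$ for a pattern $E$.
\end{definition}

\subsection{Concentration Bound}

The following is a standard Chernoff bound, derandomized by pessimistic estimators \cite{Rag88}.

\begin{claim}\label{clm:sample}
Let $\Omega$ be finite, let $g_1,\dots,g_m:\Omega\to[0,1]$, and let $\mu=\sum_ep_eg_e$ for a probability vector $p$. Let $\theta,\eta\in(0,1]$ and $k\ge5\ln(2|\Omega|)/(\theta^2\eta)$. There are indices $e_1,\dots,e_k$ such that, for all $x\in\Omega$,
\[
\Big|\frac1k\sum_{i=1}^kg_{e_i}(x)-\mu(x)\Big|\le\theta(\mu(x)+\eta).
\]
They can be found deterministically in time $|\Omega|$ times a polynomial in $m$, $k$ and the bit lengths.
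\end{claim}

\begin{proof}
Put $\lambda=\theta/3$ and $y_i(x)=g_{e_i}(x)-\mu(x)$. Consider the potential
\[
\sum_{x\in\Omega}\ \sum_{\sigma=\pm1}\ \prod_{i\le j}(1+\sigma\lambda y_i(x)),
\]
which equals $2|\Omega|$ for $j=0$. Choosing $e_j$ according to $p$ preserves it in expectation, so we can choose each $e_j$ without increasing it. In the end every product is at most $2|\Omega|$.

Fix $x$ and let $\bar y$ be the average of the $y_i(x)$. We have $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$, and $y_i^2\le|y_i|\le y_i+2\mu(x)$. Therefore
\[
|\bar y|\le\lambda(|\bar y|+2\mu(x))+\frac{\ln(2|\Omega|)}{\lambda k}.
\]
Since $\lambda\le1/3$, this gives $|\bar y|\le\theta\mu(x)+4.5\ln(2|\Omega|)/(\theta k)$, as required.
\end{proof}

\section{Bounding Sensitivity via Branching}\label{sec:branching}

This section proves the following decomposition. It says that, within a cell, every assignment pays a fixed fraction of all the weight that could be paid in that cell.

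\begin{lemma}\label{lem:decomp}
Let $t$ be an integer with $1\le t\le N/r$, and put $A=12N/t$. Every instance admits a partition of $[q]^n$ into at most $A^{r^2t}$ cells of size at most $3A^{r-1}N$, and for each cell $X$ a set of \emph{live} patterns, of total weight $L=\sum_{E\text{ live}}\omega(E)$, such that for every $x\in X$:
\begin{enumerate}
\item every pattern contained in $x$ is live, and
\item $A^{-r}L\le w(x)\le L$.
\end{enumerate}
The cells and their live patterns can be computed deterministically in time $A^{2r^2t}\cdot\poly$.
\end{lemma}

Throughout the section, let $\alpha=N/t$, so that $A=12\alpha$, and let $\eta=A^{-r}$.

\subsection{Flowers}\label{sec:flowers}

Define
\[
\beta_1=1,\qquad\beta_k=3\alpha\sum_{i=1}^{k-1}\beta_i\beta_{k-i},\qquad\theta_j=\alpha\beta_j.
\]
Then $\beta_k$ is $(3\alpha)^{k-1}$ times the $(k-1)$st Catalan number, so $\beta_k\le A^{k-1}$. Also $\theta_j\ge1$.

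We maintain an antichain $\cG$ of forbidden patterns, initially empty. A pattern is \emph{live} if it contains no member of $\cG$. For a nonempty set $H$ and $j\ge1$, the \emph{flower} with heart $H$ and petal size $j$ is
\[
\cG(H,j)=\{E\in\cG:\ H\subseteq E,\ |E|=|H|+j\}.
\]
It is \emph{large} if it has at least $\theta_j$ members. When large flowers exist, we \emph{select} one that minimizes $|H|+j$ and, subject to this, minimizes $j$. There are three kinds of moves.
\begin{itemize}
\item A \emph{heart move} inserts the heart $H$ of the selected flower.
\item A \emph{petal move} inserts $E\setminus H$ for every member $E$ of the selected flower.
\item A \emph{free move} inserts any one live pattern. It is allowed only when no flower is large.
\end{itemize}
After each move, we delete the members of $\cG$ that properly contain an inserted set.

The sets inserted by one move have equal size. They are all live, because a proper subset of a member of an antichain contains no member. So $\cG$ remains an antichain. A pattern that is not live never becomes live again, and in particular no set is inserted twice.

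\begin{claim}\label{clm:degree}
At all times, $|\cG(H,j)|<2\theta_j$ for all $H$ and $j$.
\end{claim}

\begin{proof}
Only a move that inserts sets of size $k=|H|+j$ can enlarge $\cG(H,j)$. Just before such a move, $\cG(H,j)$ is not large. For a free move this holds by definition. For the other moves, the selected flower $\cG(H',j')$ has $|H'|+j'>k$, so it follows from the selection rule.

A heart move or a free move adds only one set. In a petal move we have $j'=k$. If some inserted petal contains $H$, then $H\cap H'=\emptyset$, and such petals correspond bijectively to the members of $\cG(H\cup H',j)$. This flower has members of size $|H'|+j'$ and petal size $j<j'$, so it is not large. Thus fewer than $\theta_j$ sets are added to $\cG(H,j)$.
\end{proof}

\begin{claim}\label{clm:moves}
Every sequence of moves has length at most $2A^{r-1}N$ and contains at most $(r-1)t$ petal moves.
\end{claim}

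\begin{proof}
Consider a finite sequence of moves, and let $a_k$ be the number of sets of size $k$ that it inserts. We show $a_k\le\beta_kN$ by induction on $k$. Clearly $a_1\le N$.

Let $k\ge2$. By Claim~\ref{clm:degree} applied to singleton hearts, the final antichain has at most $2\theta_{k-1}N/k\le\theta_{k-1}N$ members of size $k$. Every other inserted set of size $k$ was deleted upon the insertion of a set of some size $i<k$. By the same claim, each such set deletes fewer than $2\theta_{k-i}$ of them. Hence
\[
a_k\le\theta_{k-1}N+2\sum_{i=1}^{k-1}\theta_{k-i}a_i\le3\alpha\sum_{i=1}^{k-1}\beta_i\beta_{k-i}N=\beta_kN.
\]
Each move inserts at least one set, so there are at most $\sum_{k\le r}A^{k-1}N\le2A^{r-1}N$ moves. For each $j\le r-1$, there are at most $a_j/\theta_j\le N/\alpha=t$ petal moves with petal size $j$.
\end{proof}

\subsection{Branching Algorithm}

We now build a decision tree. To \emph{query} a pattern $E$ is to branch on whether $E\subseteq x$. Each node carries an antichain $\cG$ and a set $U\subseteq V$, both empty at the root. At any node, let $L$ be the total weight of the live patterns, and put
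\[
\cP=\{Y\subseteq V:\ U\subseteq Y,\ |Y|\le rt,\ w(Y)<\eta L\}.
\]

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textbf{Algorithm 1:} Branch$(\cG,U)$
\begin{enumerate}
\item If $w(U)\ge\eta L$, stop. This node is a leaf.
\item Otherwise, if some flower is large, query the heart of the selected flower. On ``no'', make the heart move. On ``yes'', make the petal move. Recurse on both branches.
\item Otherwise, query a live pattern $E$ that lies in fewer than $\eta|\cP|$ members of $\cP$. On ``no'', make the free move that inserts $E$. On ``yes'', replace $U$ by $U\cup E$. Recurse on both branches.
\end{enumerate}}}
\medskip

The key point is that Step 3 can receive only a few ``yes'' answers, no matter how many queries it makes and which assignment answers them.

\begin{claim}\label{clm:halving}
The pattern required in Step 3 always exists. On every path from the root, at most $t$ queries of Step 3 are answered ``yes''.
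\end{claim}

\begin{proof}
Along a path, $U$ only grows and $L$ only decreases, so $\cP$ only shrinks. At the root,
\[
|\cP|\le\sum_{i\le rt}\binom Ni\le\Big(\frac{eN}{rt}\Big)^{rt}\le\eta^{-t}.
\]
A ``yes'' in Step 3 leaves only members of $\cP$ that contain $E$, so it multiplies $|\cP|$ by less than $\eta$.

Consider a node that is not a leaf and is reached after $y\le t$ such answers. Then $|U|\le rt$ and $w(U)<\eta L$, so $U\in\cP$. If $y=t$, we would have $|\cP|<1$, a contradiction. Thus $y<t$, and the bound on the number of answers persists at the children of the node.

For the same node, choose $Y$ uniformly from the nonempty family $\cP$. Then
\[
\sum_{E\text{ live}}\omega(E)\Pr[E\subseteq Y]\le\E\,w(Y)<\eta L=\eta\sum_{E\text{ live}}\omega(E).
\]
So some live $E$ has $\Pr[E\subseteq Y]<\eta$.
\end{proof}

\begin{claim}\label{clm:invariant}
Every assignment that reaches a node contains $U$ and contains no member of $\cG$.
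\end{claim}

\begin{proof}
This is immediate by induction, except after a petal move. In that case $x$ contains the heart $H$ and contains no member $E$ of the flower, so it contains no petal $E\setminus H$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
The cells are the sets of assignments that reach the leaves. By Claim~\ref{clm:invariant}, if $x$ reaches a leaf then all patterns in $x$ are live, and
\[
\eta L\le w(U)\le w(x)\le L.
\]

Each answer is either a move or a ``yes'' in Step 3. By Claims~\ref{clm:moves} and~\ref{clm:halving}, the depth of the tree is at most $2A^{r-1}N+t\le D:=3A^{r-1}N$. This bounds the size of each cell. By the same claims, each path has at most $(r-1)t+t=rt$ ``yes'' answers. A leaf is determined by the positions of these answers, so the number of leaves is at most
\[
\Big(\frac{eD}{rt}\Big)^{rt}\le(3e\alpha A^{r-1})^{rt}\le A^{r^2t}.
\]
At each node, we compute $\cP$ by listing at most $A^{rt}$ sets, and the remaining work is polynomial.
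\end{proof}

\section{From Cells to Sparsifiers and Algorithms}\label{sec:sparsifiers}

\subsection{Sparsifier Construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:decomp} with $t=\lceil12N/K\rceil$. Since $n\ge K$, we have $t\le24N/K\le N/r$, and also $A\le K$. We have $\log K\le\log c_0+3\log(rq/\delta)$. So for large $c_0$, the number of cells is at most
\[
K^{24r^2qn/K}\le2^{\delta n/4}.
\]
They have size at most $3K^{r-1}qn\le K^rn$ and are found in time $2^{\delta n/2}\cdot\poly$.

Fix a cell $X$ with live weight $L$, and now put $\eta=K^{-r}$. For $x\in X$ we have
\begin{equation}\label{eq:scale}
\eta L\le w(x)\le L.
\end{equation}
Obtain $f_e^\circ$ from $f_e$ by zeroing the table entries whose patterns are not live, and let $\ell_e$ be the sum of the remaining entries. Then $f_e^\circ=f_e$ on $X$, we have $0\le f_e^\circ\le\ell_e$ everywhere, and $\sum_e\ell_e=L$. Discard the constraints with $\ell_e=0$.

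Let $J$ be any nonempty group of the remaining constraints. Put $L_J=\sum_{e\in J}\ell_e$ and $w_J=\sum_{e\in J}f_e$. Apply Claim~\ref{clm:sample} with $p_e=\ell_e/L_J$, $g_e=f_e^\circ/\ell_e$ and $\theta=\eps/2$, where $\Omega$ is the set of assignments to the variables used by $J$. It gives $k=O(K^rn\log q/\eps^2)$ indices such that $\widetilde w_J=\sum_i\frac{L_J}{k\ell_{e_i}}f_{e_i}$ satisfies
\[
|\widetilde w_J(x)-w_J(x)|\le\frac\eps2\big(w_J(x)+\eta L_J\big)\qquad\text{for all }x\in X.
\]
If we partition the constraints into groups and add these functions, the total error is at most $\frac\eps2(w(x)+\eta L)\le\eps w(x)$ by \eqref{eq:scale}. Using a single group proves the existence statement.

For the algorithm, split the variables into $b=\lceil4r\delta^{-1}\log q\rceil\le K$ blocks of size at most $2n/b$. Group the constraints by the set of blocks that their scopes meet. There are at most $K^r$ groups, and each has $|\Omega|\le q^{2rn/b}\le2^{\delta n/2}$. (A group with fewer than $k$ constraints is simply kept.) The sparsifier then has size $O(K^{2r}n\log q/\eps^2)$. The time for all cells is at most $2^{\delta n/4}\cdot2^{\delta n/2}\cdot\poly$.
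\end{proof}

\subsection{Approximation Schemes}

We use the following algorithm for sparse instances.

\begin{theorem}[Theorem 27 of \cite{Gas26}, for bounded arity]\label{thm:sparse}
Fix $r$ and $q$. Let $g_1,\dots,g_s$ be functions from $[q]^n$ to a commutative ring, each depending on at most $r$ variables, where $s\ge n\ge2$. Then $\sum_x\prod_jg_j(x)$ can be computed deterministically with $2^{O(s/\sqrt{\log s})}$ ring operations and other steps.
\end{theorem}

The indicator of a cell of size $s$ is a product of $s$ such functions, so the theorem also computes sums over a cell.

\begin{proof}[Proof of Corollary~\ref{cor:scheme}]
We may assume that $n$ is large and $\eps$ is small. Put $\delta=(\log n)^{-1/(16r)}$. Then $K\le\delta^{-2}$, so $K^{2r}\le(\log n)^{1/4}$. Apply Theorem~\ref{thm:main} to each instance and intersect the partitions. We get at most $2^{p\delta n}$ cells. The cells and their sparsifiers all have size at most some $s=\Theta(n(\log n)^{1/4})$.

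Fix a cell and an index $i$, and let $L_i$ be the live weight for the $i$th instance. If $L_i=0$, then $w_i$ vanishes on the cell and we put $h_i=0$. Otherwise, cap the table entries of the terms of the sparsifier at $2L_i$, which changes nothing on the cell. Then round them down to multiples of $\tau_i=\eps K^{-r}L_i/s$. By \eqref{eq:scale}, the resulting function $\tau_ih_i$ lies in $(1\pm2\eps)w_i$ on the cell. Here $h_i$ is a sum of at most $s$ local functions with nonnegative integer values of size $n^{O(1)}$.

Use Theorem~\ref{thm:sparse} to compute the polynomial
\[
\sum_{x\text{ in the cell}}\ \prod_{i=1}^pz_i^{h_i(x)}\prod_{v=1}^nu_{x_v}
\]
in the indeterminates $z_1,\dots,z_p,u_1,\dots,u_q$. We may truncate degrees at $n^{O(1)}$ and reduce coefficients modulo $q^n+1$, so ring operations take polynomial time. The computation takes time $2^{O(n/(\log n)^{1/4})}\le2^{O(\delta n)}$. For each monomial that occurs, find an assignment that produces it by fixing the variables one at a time, and add that assignment to the list.

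Two assignments in the same cell with the same monomial use each value equally often. Their costs $w_i$ differ by a factor of at most $(1+2\eps)/(1-2\eps)$. Rescaling $\eps$ finishes the proof.
\end{proof}

\begin{remark}
Consider an unweighted CSP whose optimum is at most $Bn$. By \eqref{eq:scale}, only cells with $L\le K^rBn$ can contain an optimal assignment, and in these cells at most $L$ constraints can be violated at all. So for fixed $B$, the same argument finds and counts the optimal assignments \emph{exactly} in time $2^{o(n)}\cdot\poly$, at any density.
\end{remark}

\subsection{Partition Functions}

Here the error of the sparsifier can be corrected, because it is a polynomial of small magnitude.

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
Assume $B\ge0$ and $\delta<1$. Put $B'=B+\ln q$. As the cells partition $[q]^n$, it suffices to sum, over each cell, a function that is within $e^{-B'n}$ of $e^{-w}$ at every point of the cell. If $K^{-r}L>B'n$, the zero function will do, by \eqref{eq:scale}. So assume that $w\le K^rB'n$ on the cell.

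Choose a constant $\kappa>0$ so small that, with $d=\lceil\kappa n\rceil$, the number of partial assignments to at most $rd$ variables is $O(2^{\delta n})$. Then choose a constant $\gamma\in(0,1)$ with $(e\gamma/\kappa)^\kappa\le e^{-B'-2}$. Compute a sparsifier $\widetilde w$ on the cell with a constant accuracy $\eps\le\gamma/(K^rB')$. It has size $O(n)$, and $\Delta=\widetilde w-w$ satisfies $|\Delta|\le\gamma n$ on the cell.

Let $T(u)=\sum_{i<d}u^i/i!$. On the cell we have $|T(\Delta)|\le e^n$ and
\[
\big|e^{-w}-e^{-\widetilde w}T(\Delta)\big|\le\big|e^\Delta-T(\Delta)\big|\le e^{\gamma n}\Big(\frac{e\gamma n}{d}\Big)^d\le e^{-(B'+1)n}.
\]
The function $e^{-\widetilde w}$ is a product of $O(n)$ local factors with values in $[0,1]$. Round their tables to $O(n)$ bits so that the product $G$ is within $e^{-(B'+2)n}$ of $e^{-\widetilde w}$. Then $G\cdot T(\Delta)$ is within $2e^{-(B'+1)n}\le e^{-B'n}$ of $e^{-w}$ on the cell.

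It remains to sum $G\cdot T(\Delta)$ over the cell exactly. Multiplying by $\Delta$ repeatedly, expand $T(\Delta)$ as a linear combination of indicators of partial assignments to at most $rd$ variables. There are $O(2^{\delta n})$ terms, and their coefficients are rationals of polynomial length. Each term requires one sum of a product of $O(n)$ local factors. After clearing denominators and working modulo a large power of two, Theorem~\ref{thm:sparse} computes this sum in time $2^{o(n)}$. The total time is $2^{2\delta n+o(n)}\cdot\poly$, and $\delta$ is arbitrary.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Dependence on the Accuracy}

We prove Theorem~\ref{thm:lower}. The idea is that a cell containing many cheap assignments must describe a constant fraction of the constraints. We write Boolean values as $\pm1$. Put
\[
\rho=2^{-8},\qquad\delta_0=\rho^2/4,\qquad d=\Big\lfloor\Big(\frac{\rho}{64\eps}\Big)^2\Big\rfloor\ge1.
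\]
Let $h$ be the largest multiple of $d$ with $2h\le n$. For large $n$, we have $h\ge n/4$ and $d\le\sqrt h$.

Take two sets of $h$ vertices and split each into $d$ equal parts. Let $\cF$ be the family of $d$-regular bipartite graphs formed by placing a perfect matching between each left part and each right part. Then
\[
|\cF|=((h/d)!)^{d^2}\ge(h/(ed))^{hd}.
\]
By Marcus, Spielman and Srivastava \cite{MSS15}, the edges of any $d$-regular bipartite graph $G$ can be signed so that the signed $h\times h$ biadjacency matrix $M_G$ has operator norm at most $2\sqrt d$. The instance for $G$ has the constraint $x_uy_v=M_G(u,v)$ for each edge $uv$, where $x,y\in\{\pm1\}^h$. The other $n-2h$ variables are unused. Its cost is
\[
w=(hd-x^\top M_Gy)/2.
\]

\begin{claim}\label{clm:many}
For uniform $x,y$ and large $h$, we have $\Pr[x^\top M_Gy\ge\rho h\sqrt d/4]\ge e^{-3\rho^2h}$.
\end{claim}

\begin{proof}
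Let $z=M_Gy$. The second and fourth moments give $\E|z_u|\ge\sqrt{d/3}$ for each $u$. Also $\|z\|_1\le\sqrt h\|z\|_2\le2h\sqrt d$ always. So $\|z\|_1\ge h\sqrt d/2$ for at least $1/20$ of all $y$.

Fix such a $y$. Let $\xi_u$ be independent signs of mean $\rho$, and put $x_u=\xi_u\,\mathrm{sign}(z_u)$, with $\mathrm{sign}(0)=1$. Then $x^\top z$ has mean at least $\rho h\sqrt d/2$ and variance at most $4dh$. By Chebyshev's inequality, with probability $1-o(1)$ both $x^\top z\ge\rho h\sqrt d/4$ and $\sum_u\xi_u\le2\rho h$. On this event, the density of $x$ with respect to the uniform distribution is $\prod_u(1+\rho\xi_u)\le e^{2\rho^2h}$. So the event has uniform probability at least $(1-o(1))e^{-2\rho^2h}$.
\end{proof}

\begin{claim}\label{clm:mgf}
Let $M$ be an $h\times h$ matrix with $\|M\|\le2\sqrt d$. If $x^\top My\ge\rho h\sqrt d/8$ with probability at least $e^{-4\rho^2h}$ for uniform $x,y$, then $\|M\|_F^2\ge\rho hd/4$.
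\end{claim}

\begin{proof}
Let $\lambda=1/(4\sqrt d)$, let $\sigma_i$ be the singular values of $M$, and let $g$ be a standard Gaussian vector. Using $\cosh u\le e^{u^2/2}$ twice, and then $\lambda\sigma_i\le1/2$,
\[
\E e^{\lambda x^\top My}\le\E e^{\lambda g^\top My}\le\E e^{\lambda^2\|M^\top g\|_2^2/2}=\prod_i(1-\lambda^2\sigma_i^2)^{-1/2}\le e^{\|M\|_F^2/(16d)}.
\]
By hypothesis, the left side is at least $e^{-4\rho^2h+\rho h/32}=e^{\rho h/64}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that the instance of every $G\in\cF$ has a cover as in the theorem, with the same $s$. We show $s=\Omega_r(hd)$, which is $\Omega_r(n/\eps^2)$. We may assume $s\le hd$.

Fix $G$. There are at most $2^{\delta_0n}\le e^{\rho^2h}$ cells. By Claim~\ref{clm:many}, one of them contains an $e^{-4\rho^2h}$ fraction of all assignments, each having $w\le hd/2-\rho h\sqrt d/8$. Take the approximating instance of this cell, cap its entries at $2hd$, and round them down to multiples of $1/s$. On the cell, the resulting cost $\widehat w$ satisfies
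\[
|\widehat w-w|\le\eps hd+1\le\rho h\sqrt d/32.
\]
Let $X_G$ be the set of assignments in the cell with $\widehat w\le hd/2-3\rho h\sqrt d/32$. Then $X_G$ has density at least $e^{-4\rho^2h}$, and $x^\top M_Gy\ge\rho h\sqrt d/8$ throughout $X_G$. Moreover, $X_G$ is determined by the cell and $\widehat w$, and hence by $O_r(s\log n)$ bits.

Let $\cF'\subseteq\cF$ be a nonempty class of graphs with the same set $X_G$, and let $M$ be the average of their matrices $M_G$. Claim~\ref{clm:mgf} applies to $M$. For independent uniform $G,G'\in\cF'$, it gives
\[
\E|G\cap G'|\ge\E\langle M_G,M_{G'}\rangle=\|M\|_F^2\ge\rho hd/4.
\]
So there is a graph $G_0$ with which at least a $\rho/8$ fraction of $\cF'$ shares at least $\rho hd/8$ edges. Such a graph is specified by the set of shared edges and by the right endpoint of each remaining edge within its part. Therefore
\[
|\cF'|\le(8/\rho)\,2^{hd}\,(h/d)^{(1-\rho/8)hd}.
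\]
Comparing with $|\cF|$, the number of distinct sets $X_G$ is at least
\[
\frac\rho8\Big(\frac{(h/d)^{\rho/8}}{2e}\Big)^{hd}=n^{\Omega(hd)},
\]
since $h/d\ge\sqrt h$. Thus $s=\Omega_r(hd)$.
\end{proof}

\subsection{Dependence on the Number of Cells}

For fixed $r$ and $q$, the ratio $K^r$ in \eqref{eq:scale} is optimal up to powers of $\log(1/\delta)$, even for cells of arbitrary form.

\begin{claim}\label{clm:sens}
Let $f_e(x)=\prod_{v\in e}x_v$ for all $r$-subsets $e$ of $[n]$, and let $\delta n\ge r$. Suppose $\{0,1\}^n$ is covered by at most $2^{\delta n}$ nonempty sets $X$, each satisfying $\sum_e\max_Xf_e\le C\min_Xw$. Then $C\ge(4\delta)^{-r}$.
\end{claim}

\begin{proof}
Note that $C\ge1$. Put $k=\lfloor n/(2C^{1/r})\rfloor$ and $z=C^{1/r}k\le n/2$. It suffices to show $k\le\delta n$, so assume $k\ge r$. The members of $X$ of Hamming weight $k$, viewed as sets, together contain at most $C\binom kr\le\binom zr$ sets of size $r$. By Lov\'asz's form of the Kruskal--Katona theorem \cite{Lov79}, there are at most $\binom zk\le2^{-k}\binom nk$ such members. So the cover needs at least $2^k$ sets.
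\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that every weighted CSP of bounded arity splits into subexponentially many simple pieces, on each of which it has a sparsifier of optimal linear size. As a result, algorithms for sparse instances carry over to dense ones with a loss of only $1+\eps$ in the cost. Theorem~\ref{thm:lower} shows that an exact algorithm for dense instances cannot come from a decomposition of this kind.

\textbf{The optimal tradeoff.} Our cells have size about $\delta^{-(r-1)}n$ by Lemma~\ref{lem:decomp}, while our sparsifiers have size about $\delta^{-r}n/\eps^2$. Claim~\ref{clm:sens} shows that a better bound on the total sensitivity cannot close this gap. However, the assignments in that example have low entropy, so they need fewer samples. We expect that a counting bound in the style of \cite{Kar93,BGP26}, applied inside each cell, can exploit this in general.

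\begin{conjecture}
For fixed $r$ and $q$, Theorem~\ref{thm:main} holds with sparsifiers of size
\[
O\left(\frac{n\,\log^{O(1)}(2/\delta)}{\delta^{r-1}\eps^2}\right).
\]
\end{conjecture}

\begin{thebibliography}{DHMTW14}

\bibitem[BMS15]{BMS15} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.}, 2015.

\bibitem[BSS12]{BSS12} J. Batson, D. Spielman and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.

\bibitem[BK96]{BK96} A. Bencz\'ur and D. Karger. Approximating $s$-$t$ minimum cuts in $\widetilde O(n^2)$ time. STOC 1996.

\bibitem[BP14]{BP14} \'E. Bonnet and V. Th. Paschos. Sparsification and subexponential approximation. arXiv:1402.2843, 2014.

\bibitem[BG25]{BG25} J. Brakensiek and V. Guruswami. Redundancy is all you need. STOC 2025. arXiv:2411.03451.

\bibitem[BGP26]{BGP26} J. Brakensiek, V. Guruswami and A. Putterman. Multiplicative error set system sparsification: A simpler proof via chain length contraction. arXiv preprint, May 2026.

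\bibitem[CIP06]{CIP06} C. Calabro, R. Impagliazzo and R. Paturi. A duality between clause width and clause density for SAT. CCC 2006.

\bibitem[CS24]{CS24} M. Campos and W. Samotij. Towards an optimal hypergraph container lemma. arXiv:2408.06617, 2024.

\bibitem[CKST19]{CKST19} C. Carlson, A. Kolla, N. Srivastava and L. Trevisan. Optimal lower bounds for sketching graph cuts. SODA 2019.

\bibitem[DHMTW14]{DHMTW14} H. Dell, T. Husfeldt, D. Marx, N. Taslaman and M. Wahl\'en. Exponential time complexity of the permanent and the Tutte polynomial. \emph{ACM Trans. Algorithms}, 2014.

\bibitem[Gas26]{Gas26} S. Gaspers. A refutation of \#ETH via Ring CSPs, and its algorithmic consequences. arXiv:2612.34699, 2026.

\bibitem[IPZ01]{IPZ01} R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? \emph{J. Comput. System Sci.}, 2001.

\bibitem[Kar93]{Kar93} D. Karger. Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. SODA 1993.

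\bibitem[KPS24]{KPS24} S. Khanna, A. Putterman and M. Sudan. Code sparsification and its applications. SODA 2024.

\bibitem[KKN26]{KKN26} T. Koana, S. Kumabe and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

\bibitem[KK15]{KK15} D. Kogan and R. Krauthgamer. Sketching cuts in graphs and hypergraphs. ITCS 2015.

\bibitem[KPSXZ26]{KPSXZ26} M. Kundu, F. Panolan, S. Saurabh, J. Xue and M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.

\bibitem[LS10]{LS10} M. Langberg and L. Schulman. Universal $\eps$-approximators for integrals. SODA 2010.

\bibitem[LLS01]{LLS01} Y. Li, P. Long and A. Srinivasan. Improved bounds on the sample complexity of learning. \emph{J. Comput. System Sci.}, 2001.

\bibitem[Lit88]{Lit88} N. Littlestone. Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm. \emph{Machine Learning}, 1988.

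\bibitem[Lov79]{Lov79} L. Lov\'asz. \emph{Combinatorial Problems and Exercises}, Problem 13.31. North-Holland, 1979.

\bibitem[LMW26]{LMW26} S. Lovett, R. Meka and Y. Wang. Moonflowers and code sparsification. arXiv:2605.08676, 2026.

\bibitem[MSS15]{MSS15} A. Marcus, D. Spielman and N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.}, 2015.

\bibitem[Rag88]{Rag88} P. Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. \emph{J. Comput. System Sci.}, 1988.

\bibitem[ST15]{ST15} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.}, 2015.

\end{thebibliography}

\end{document}
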